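\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\W}{\mathbb W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dG}{d\Gamma}
\newcommand{\nG}{\delta\Gamma}
\newcommand{\HF}{{\rm HF}}
\newcommand{\TF}{{\rm TF}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The correlation energy of heavy atoms}
\author{Claude}
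\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a neutral non-relativistic atom of nuclear charge $Z$ we prove that the ground state energy and the Hartree--Fock energy satisfy
$E(Z)=E^{\HF}(Z)-\frac{2(1-\log 2)}{3\pi^2}Z\log Z+o(Z\log Z)$.
This establishes the $Z\log Z$ law predicted by Kunz and Rueedi.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to find the leading asymptotics of the correlation energy of a heavy atom. This is the amount by which the true ground state energy lies below the Hartree--Fock energy, and thus the error made in the basic approximation of quantum chemistry. Kunz and Rueedi \cite{KR} predicted that for a neutral atom of nuclear charge $Z$ it grows like $Z\log Z$. The expected coefficient, $0.0207$ in atomic units, results from inserting the Thomas--Fermi density in the formula of Macke \cite{Ma} and Gell-Mann and Brueckner \cite{GB} for the uniform electron gas. A comparison with numerical data is found in \cite{BCGP}. We prove the prediction for the full Coulomb Hamiltonian.

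The energy of large atoms has been studied for a long time. Lieb and Simon \cite{LS} showed that the leading term, of order $Z^{7/3}$, is given by Thomas--Fermi theory. The Scott correction of order $Z^2$ was established in \cite{Hu,SW,IS}, and the Dirac--Schwinger term of order $Z^{5/3}$ by Fefferman and Seco \cite{FeSe}. None of these terms sees correlations. Indeed, Bach \cite{Ba} and Graf and Solovej \cite{GS} proved that the Hartree--Fock energy is correct up to $O(Z^{5/3-\delta})$ for some small $\delta>0$. As far as we know, these are the best earlier bounds on the correlation energy of a large atom.

Correlation energies have recently been computed for translation invariant systems. For fermions on a torus in the mean-field regime this was done by Hainzl, Porta, and Rexze \cite{HPR} for weak potentials, by Benedikter, Nam, Porta, Schlein, and Seiringer \cite{BNPSS} in the random phase approximation, and by Christiansen, Hainzl, and Nam \cite{CHN1,CHN2} for the Coulomb potential. An upper bound for a dense Fermi gas in the thermodynamic limit was given in \cite{BLPS}. In these works the orbitals are plane waves. In an atom they solve a nonlinear equation and are not explicit, the local Fermi momentum ranges from $Z$ to $1$, and many levels may lie very close to the Fermi level.

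Our lower bound rests on the idea by which Fournais and Solovej \cite{FS} proved the Lee--Huang--Yang formula for the Bose gas. They localize the interaction by sliding and split it according to projections. They then complete a square around the positive quartic term, which is never estimated but absorbs terms that could not be controlled otherwise. Most of what remains is handled by a gap in the kinetic energy. An atom has no useful gap, and we therefore put \emph{all} the interaction among the levels near the Fermi level inside the square (Lemma~\ref{lem:split}). The price is proportional to the number of such levels. It is of lower order because almost no classical orbit in the Thomas--Fermi potential is periodic. For fermions on the torus, squares were completed in \cite{CHN2}, and bounds on pair operators by the kinetic energy go back to \cite{HPR}. Other borrowed ideas are credited where they appear.

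We now state the result. The Hamiltonian of the neutral atom is
\begin{equation}
H=\sum_{i=1}^Z\Big(-\tfrac12\Delta_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\quad\text{on }\bigwedge^Z\fh,\qquad \fh=L^2(\R^3;\C^2).
\end{equation}
Let $E(Z)$ be the bottom of its spectrum, and let $E^\HF(Z)$ be the infimum of $\langle\Psi,H\Psi\rangle$ over all normalized Slater determinants.

\begin{theorem}[The correlation energy]\label{thm:main}
As $Z\to\infty$ through the integers,
\begin{equation}
E(Z)=E^\HF(Z)-A_{\rm c}\,Z\log Z+o(Z\log Z),\qquad A_{\rm c}=\frac{2(1-\log2)}{3\pi^2}.
\end{equation}
\end{theorem}

Besides standard tools we use two deep results, which are quoted as Theorems~\ref{thm:solovej} and \ref{thm:aperiodic}. The published proof of the second is computer assisted. We need it only for the constant in the lower bound on $E(Z)$. The upper bound, and the fact that the correlation energy has exact order $Z\log Z$, do not depend on it. Our proof gives no rate of convergence, and the term of order $Z$ remains open.

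\section{Facts about the Hartree--Fock atom}\label{sec:facts}

Throughout, $Z$ is large and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $Z$, and $X\asymp Y$ if also $Y\lesssim X$. Dependence of $C$ on the parameters of Section~\ref{sec:params} is always indicated.

By \cite{LSHF} the infimum $E^\HF(Z)$ is attained. We fix a minimizer $\Omega$ and let $P$ be the projection onto its orbitals, $Q=1-P$, and $\rho(x)={\rm tr}_{\C^2}P(x,x)$. Put
\[
\phi=\frac Z{|x|}-\rho*\frac1{|x|},\qquad K(x,y)=\frac{P(x,y)}{|x-y|},\qquad h=-\tfrac12\Delta-\phi-K .
\]
The operator $h$ is self-adjoint on $H^2$. The orbitals can be taken to be eigenfunctions for its $Z$ lowest eigenvalues. The highest of these is denoted $\mu$, and $\mu\le0$. We set
\[
e=|h-\mu|=(Q-P)(h-\mu),\qquad \Pi_\eta=\one(e\le\eta),\qquad \nu_\eta(x)={\rm tr}_{\C^2}\Pi_\eta(x,x).
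\]

The Thomas--Fermi potential of the neutral atom is $\phi^\TF(x)=Z^{4/3}\phi_1(Z^{1/3}x)$. Here $\phi_1$ is radial, smooth away from $0$, and $\phi_1\asymp\min\{|x|^{-1},|x|^{-4}\}$. The density $\rho^\TF=(2\phi^\TF)^{3/2}/(3\pi^2)$ has integral $Z$, see \cite{LS}.

\begin{theorem}[Solovej {\cite[Theorem 1.4]{So}}]\label{thm:solovej}
There are universal constants $C,\eps_0>0$ such that $|\phi(x)-\phi^\TF(x)|\le C|x|^{-4+\eps_0}+C$ for all $x\ne0$.
\end{theorem}

\begin{theorem}[Fefferman and Seco \cite{FeSeAp}]\label{thm:aperiodic}
The function $J\mapsto\int_0^\infty(2\phi_1(r)-J^2r^{-2})_+^{1/2}dr$ has a nowhere vanishing second derivative for $0<J<\max_r(2r^2\phi_1(r))^{1/2}$.
\end{theorem}

The first derivative of this function is minus the angle between consecutive apsides of the zero energy orbit of $\frac12p^2-\phi_1$ with angular momentum $J$. Hence only countably many values of $J$ give periodic orbits.

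We introduce the scales $\ell_0=Z^{-1/3}$, $k_0=Z^{2/3}$, $\ell_*=Z^{-1/6}$ and the radial functions
\begin{equation}
k(x)=\max\Big\{Z^{1/3},\min\big\{Z,(Z/|x|)^{1/2},|x|^{-2}\big\}\Big\},\qquad
w=k\max\{1,k/k_0\},\qquad \theta=k/\ell_0 .
\end{equation}
One should think of $k$ as the local Fermi momentum, of $w$ as a bound on the local density of states, and of $\theta$ as the energy resolution down to which this bound holds. The next two lemmas are proved in Appendix~\ref{app:HF}.

\begin{lemma}[The mean field]\label{lem:HF}
\begin{enumerate}
\item[(a)] $\rho\lesssim k^3$.
\item[(b)] $\int|K(x,y)|^2dy\lesssim k(x)^5$, and $\|\one_{|x|\ge\ell}K\|\lesssim k(\ell)$ for $\ell\ge0$. In particular $\|K\|\lesssim Z$.
\item[(c)] $\int_{|x|\ge\ell_*/2}\rho\lesssim Z^{1/2}$ and $|\mu|\lesssim Z^{2/5}$.
\item[(d)] For $\frac1{2Z}\le|x|\le10\ell_*$ we have $\phi+\mu\asymp k^2$ and $|\nabla\phi|\lesssim k^2/|x|$. Moreover, $Z^{-4/3}(\phi(\ell_0\,\cdot)+\mu)\to\phi_1$ in $C^1_{\rm loc}(\R^3\setminus\{0\})$.
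\end{enumerate}
\end{lemma}

\begin{lemma}[Spectral windows]\label{lem:window}
If $|x|\le4\ell_*$ and $\min\{\theta(x),Z\}\lesssim\eta\lesssim k(x)^2$, then
\begin{equation}\label{eq:window}
\nu_\eta(x)\lesssim w(x)\eta,\qquad
\|\one_{B(x,r)}\Pi_\eta\|^2\lesssim\frac{r\,w(x)\eta}{k(x)^2},
\end{equation}
the second provided $|x|\ge1/Z$ and $r\le|x|/8$. For $Z\lesssim\eta\lesssim Z^2$ we also have
\begin{equation}\label{eq:virial}
\Pi_\eta|x|^{-1}\Pi_\eta\lesssim\eta/k_0 .
\end{equation}
\end{lemma}

In the bulk $|x|\asymp\ell_0$ we need two sharper statements, on windows much wider and much narrower than $Z$. They are proved in Appendix~\ref{app:weyl}.

\begin{theorem}[Local Weyl law]\label{thm:weyl}
Let $Z\to\infty$ with $x/\ell_0$ in a compact subset of $\R^3\setminus\{0\}$, $\eta/Z\to\infty$, and $\eta/Z^{4/3}\to0$. Put $\kappa=(2\phi(x)+2\mu)^{1/2}$. Fix piecewise continuous functions $F_1,F_2$ with $|F_j(s)|\lesssim(1+|s|)^{-1}$, a function $c\in C_0^\infty(\R^3)+\C$, and $\xi\in\R^3$. For a unit vector $\sigma\in\C^2$ let $\psi_j=F_j((h-\mu)/\eta)\delta_x\sigma$. Then
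\begin{equation}\label{eq:weyl}
\frac1{\kappa\eta}\Big\langle\psi_1,e^{i\eta\xi\cdot(\,\cdot\,-x)/\kappa}\,c(-i\nabla/\kappa)\psi_2\Big\rangle\to
\frac1{8\pi^3}\int_{S^2}c(\omega)\int_\R\overline{F_1(s+\xi\cdot\omega)}F_2(s)\,ds\,d\omega .
\end{equation}
\end{theorem}

\begin{theorem}[Few levels at the Fermi level]\label{thm:few}
For every compact $X\subset\R^3\setminus\{0\}$,
\[
\lim_{\delta\to0}\ \limsup_{Z\to\infty}\ Z^{-5/3}\sup_{x\in\ell_0X}\nu_{\delta Z}(x)=0 .
\]
\end{theorem}

\section{Particle-hole reformulation of the problem}

We write $\dG(Y)=\sum_iY_i$ and $\nG(Y)=\dG(Y)-\Tr(YP)$. If $\Pi$ is a projection commuting with $P$ and $f\ge0$, we define
\[
n(f;\Pi)=\nG(Q\Pi f\Pi Q)-\nG(P\Pi f\Pi P)\ge0 .
\]
This counts the particles and holes in $\Ran\Pi$ with weight $f$. The total number of excitations is $n_+=n(1;1)$, and their energy is
\[
H_0=n(e;1)=\nG(h-\mu).
\]
There are equally many particles and holes. As usual we identify $\bigwedge^Z\fh$ with a subspace of the fermionic Fock space over $Q\fh\oplus\overline{P\fh}$. Then $\Omega$ is the vacuum and $H_0$ is the second quantization of $e$.

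Let $a^*,a$ be the usual creation and annihilation operators, and $(f_n)$ an orthonormal basis of $\fh$. From $\dG(XY)=\sum_na^*(Xf_n)a(Y^*f_n)$ and $\|a^*(f)\|=\|f\|$ we get
\begin{equation}\label{eq:CSp}
\|\dG(XY)\Psi\|^2\le\|X\|_2^2\,\langle\Psi,\dG(Y^*Y)\Psi\rangle .
\end{equation}
If $X=PX$ and $\Tr XY=0$, we may anticommute the two factors first and obtain
\begin{equation}\label{eq:CSh}
\|\dG(XY)\Psi\|^2\le\|Y\|_2^2\,\langle\Psi,-\nG(XX^*)\Psi\rangle .
\end{equation}

Following Fefferman and de la Llave \cite{FdL}, we write the Coulomb potential as an integral over balls. Fix a non-zero radial $g\in C_0^\infty(B(0,1))$ with $0\le g\le1$. For a ball $B=B(z,r)$ let $g_B=g((\,\cdot\,-z)/r)$. By scaling there is a constant $c_g>0$ with
\[
\frac1{|x-y|}=\int g_B(x)g_B(y)\,dm,\qquad dm=c_g\,r^{-5}dr\,dz .
\]
We remove the Hartree--Fock part from the contribution of each ball and define
\begin{align}
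\cN(g)&=\dG(g)^2-\dG(g^2)-(\Tr gP)^2+\Tr(gPgP)-2\nG\big(\Tr(gP)g-gPg\big)\label{eq:N1}\\
&=\nG(g)^2-\|QgP\|_2^2-\nG\big(g(Q-P)g\big).\label{eq:N2}
\end{align}
This is $\nG(g)^2$ normal ordered with respect to $\Omega$. In particular $\cN(g)\Omega=\dG(QgP)^2\Omega$. Integrating \eqref{eq:N1} gives the exact identity of forms
\begin{equation}\label{eq:H}
H=E^\HF(Z)+H_0+\frac12\int\cN(g_B)\,dm .
\end{equation}

\section{Strategy of the proof and the various parameters}\label{sec:params}

In the bulk of the atom the Fermi wavelength is $1/k_0$ and the screening length is comparable to the size $\ell_0$. The scales between these two lengths are perturbative. Each contributes the same amount, of order $Z$, to the second order energy, and $\log(k_0\ell_0)=\frac13\log Z$. We can therefore afford errors of order $Z$ on a few scales, but only $o(Z)$ on a typical scale.

The lower bound uses five parameters, which are independent of $Z$ and are chosen in the following order.
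\begin{itemize}
\item $\gamma\in(0,\frac12)$ is the fraction of $H_0$ set aside to absorb errors.
\item $R$, a large power of $2$, delimits the bulk $R^{-1}\lesssim|x|/\ell_0\lesssim R$.
\item $\delta\in(0,1)$ is small. The levels with $e\le\delta\theta$ are treated by positivity alone.
\item $\eps$ is small and $L$ is large. Balls with $r>\eps\ell_0$ or $r\le L/\theta$ are estimated crudely.
\end{itemize}
With $C$ a sufficiently large constant we require
\begin{equation}\label{con}
\eps\le\frac1{10R},\qquad C\Big(\frac{\eps^{1/2}}\delta+\frac1{L\delta}\Big)\le\gamma .
\end{equation}
The main term comes from excitations of energy above
\[
\eta_*=Z\log^2Z .
\]
Since $H_0$ is of order $Z\log Z$ in the ground state, such excitations are rare. This is why second order perturbation theory can be justified for them.

The first square is completed in Section~\ref{sec:loc}, and the resulting errors are estimated in Section~\ref{sec:errors}. The second order energy is evaluated in Section~\ref{sec:second}. In Section~\ref{sec:proof} it is extracted by the second square, from Appendix~\ref{app:square}, and matched by a trial state.

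\section{Localization}\label{sec:loc}

\subsection{Setup and notation}

A ball with $r\le\ell_0$ is called \emph{near} if $|z|\le\ell_*$ and \emph{far} otherwise. To a near ball we assign the number $\ell\in2^{\mathbb Z}\ell_0$ with $\ell/2<|z|+r+1/Z\le\ell$. The near balls with a given $\ell$ form a \emph{zone}. Within a zone, $k,w,\theta$ denote the values at $|x|=\ell$, and $\lambda=\ell/\ell_0$. Thus
\begin{equation}\label{eq:scales}
\frac k{k_0}\asymp\min\{\lambda^{-1/2},\lambda^{-2}\},\quad
\frac w{k_0}\asymp\min\{\lambda^{-1},\lambda^{-2}\},\quad
S_\ell:=\ell^3kw^2\asymp Z\min\{\lambda^{1/2},\lambda^{-3}\}.
\end{equation}
The zones with $R^{-1}\le\lambda\le R$ are the \emph{bulk zones}. The balls of a zone with radius in $(r/2,r]$, for $r\in2^{\mathbb Z}\ell_0$, form a \emph{cell}. For a cell we have
\begin{equation}\label{eq:cell}
m(\text{cell})\lesssim\ell^3r^{-4},\qquad\int_{\rm cell}g_B(x)\,dm\lesssim r^{-1}.
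\end{equation}
A near ball is called \emph{main} if $L/\theta<r\le\eps\ell_0$.

On Hilbert--Schmidt operators $b$ from $P\fh$ to $Q\fh$ we define the pair energy $\cD b=[h,b]=eb+be$.

\begin{lemma}\label{lem:ball}
Let $B$ be near, $\eta\gtrsim\min\{\theta,Z\}$, and $\hat\eta=\min\{\eta,k^2\}$.
\begin{enumerate}
\item[(a)] If $\eta\lesssim k^2$, then $\Tr(g_B\Pi_\eta)\lesssim r^3w\eta$ and $\|g_B^{1/2}\Pi_\eta\|^2\lesssim w\eta\min\{rk^{-2},r^3\}$.
\item[(b)] $\Tr(g_BP\Pi_\eta)\lesssim r^3w\hat\eta$, also for $\eta=\infty$.
\item[(c)] If $r\gtrsim1/k$ and $\eta\ge k/r$, then $\|\one(\eta<\cD\le4\eta)Qg_BP\|_2^2\lesssim(k/r\eta)^2r^3w\hat\eta$.
\item[(d)] $\|Qg_BP\|_2^2\lesssim r^2kw$.
\end{enumerate}
\end{lemma}

\begin{proof}
Either $k(x)\asymp k$ on the doubled ball $2B$, or $r\asymp\ell\lesssim\ell_0$. In the second case $k\lesssim k(x)\lesssim k(\ell/|x|)^{1/2}$ and $w(x)\lesssim w\ell/|x|$ on $2B$. Only singularities $|x|^{-s}$ with $s\le5/2$ occur below, so all integrals over $2B$ obey the same bounds in both cases.

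The traces in (a) and (b) are bounded by integrating \eqref{eq:window} or $\rho\lesssim k^3$. The norm in (a) is at most the trace, which suffices if $r,|z|\lesssim1/Z$. Otherwise we use \eqref{eq:window} if $r\le|z|/8$ and \eqref{eq:virial} if $r>|z|/8$.

For (c) let $S=P\Pi_{4\eta}$. The left side is at most $\eta^{-2}\|[h,g_B]S\|_2^2$, and
\[
[h,g_B]=-\nabla g_B\cdot\nabla-\tfrac12\Delta g_B-Kg_B+g_BK .
\]
By Lemma~\ref{lem:HF}(b) we have $\|K\one_B\|\lesssim k/r$ and
\[
\|\one_{2B}K\|_2^2\lesssim r^3k^5\lesssim(k/r)^2r^3w\hat\eta ,
\]
where we used $kr^3\le Z\ell_0^3=1$ and $\hat\eta\gtrsim k/r$. This and (b) control the last three terms. For the first, let $\chi$ be a cutoff to $2B$ which is $1$ on $B$. The range of $S$ is spanned by eigenfunctions of $h$ with non-positive eigenvalues. Testing their equations with $\chi^2$ gives
\[
\|\nabla\chi S\|_2^2\lesssim\Tr\big((|\nabla\chi|^2+\chi^2\phi_+)S\big)+\|\chi S\|_2\|\chi KS\|_2\lesssim k^2r^3w\hat\eta .
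\]
This proves (c).

If $r\le1/k$, then (d) follows from (b). Otherwise we use (b) for the pairs with $\cD\le k/r$, noting that $k/r\ge\theta$, and we sum (c) over dyadic $\eta\ge k/r$.
\end{proof}

\begin{lemma}\label{lem:global}
For $0<\eps\le1$ we have
\[
\int_{r>\eps\ell_0}\|Qg_BP\|_2^2\,dm\lesssim\eps^{-2}Z,\qquad n_+\lesssim Z^{2/3}+Z^{-2/3}H_0 .
\]
\end{lemma}

\begin{proof}
Since $\|QgP\|_2^2=\frac12\iint|P(x,y)|^2(g(x)-g(y))^2$, we have
\[
I(r):=r^{-3}\int\|Qg_BP\|_2^2\,dz\asymp\iint|P(x,y)|^2\min\{1,|x-y|^2/r^2\}\,dx\,dy .
\]
Hence $I(r)\lesssim I(\eps\ell_0)$ for $r\ge\eps\ell_0$. Lemma~\ref{lem:ball}(d) for near balls and Lemma~\ref{lem:HF}(c) for far balls give
\[
I(\eps\ell_0)\lesssim(\eps\ell_0)^{-1}\sum_\ell\ell^3kw+Z^{1/2}\lesssim\eps^{-1}Z^{2/3}.
\]
Integration against $r^{-2}dr$ proves the first bound.

The number of holes with $e>Z^{2/3}$ is at most $Z^{-2/3}H_0$. Since $\theta\ge Z^{2/3}$, the number of the other holes is at most $\int_{|x|>\ell_*}\rho+C\int_{|x|\le\ell_*}w\theta\lesssim Z^{2/3}$.
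\end{proof}

\subsection{Potential energy splitting}

Let $g=g_B$ with $B$ main. We split $1=\Pi^-+\Pi^0+\Pi^+$, where
\[
\Pi^0=\Pi_{\delta\theta},\qquad\Pi^-=P(1-\Pi^0),\qquad\Pi^+=Q(1-\Pi^0).
\]
We write $g_{\alpha\beta}=\Pi^\alpha g\Pi^\beta$ and decompose $g=d+y+y^*$ with
\[
d=g_{--}+g_{00}+g_{++},\qquad y=g_{-+}+g_{-0}+g_{0+}.
\]
Put $D_B=\nG(d)$ and $A_B=\dG(y)$. Each term of $A_B$ annihilates an excitation of energy above $\delta\theta$. The operator $D_B$ contains all transitions among the remaining levels, including those that create pairs.

The next lemma is the counterpart of the potential energy decomposition in \cite{FS}. The role of their quartic term is played by $D_B^2$.

\begin{lemma}[Completion of the square]\label{lem:split}
Let $\cL_B=\Tr(g\Pi^0)\|g^{1/2}\Pi^0\|^2$. Then
\[
\cN(g)\ge(D_B+2A_B)^*(D_B+2A_B)+A_B^2+A_B^{*2}-2A_B^*A_B-C\cL_B-C\,n(g;1-\Pi^0).
\]
\end{lemma}

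\begin{proof}
We drop the index $B$. Since $\nG(g)=D+A+A^*$, we have the identity
\[
\nG(g)^2=(D+2A)^*(D+2A)+A^2+A^{*2}-2A^*A+\dG(Y)
\]
with $Y=[y,y^*]+[y,d]+[d,y^*]$. Multiplying out the blocks gives
\[
\Tr(YP)=\|QgP\|_2^2-\|Qg_{00}P\|_2^2
\]
and
\begin{equation}\label{eq:onebody}
Y-g(Q-P)g=g_{--}^2-g_{++}^2+\sum_{\alpha,\beta}g_{\alpha0}\big(s_{\alpha\beta}-(Q-P)\big)g_{0\beta},
\end{equation}
with numbers $s_{\alpha\beta}\in\{0,\pm1\}$. Note that $\|Qg_{00}P\|_2^2\le\|g_{00}\|_2^2\le\cL_B$. By \eqref{eq:N2} it remains to estimate $\nG$ of the terms in \eqref{eq:onebody}.

The $++$ and $--$ blocks are bounded by $Cn(g^2;1-\Pi^0)\le Cn(g;1-\Pi^0)$. The $00$ block has trace norm at most $2\cL_B$. The $0+$ and $-+$ blocks have the form $Xg^{1/2}\Pi^+$ with $\|X\|_2^2\le4\cL_B$, so \eqref{eq:CSp} bounds them by $C\cL_B+Cn(g;1-\Pi^0)$. The $-0$ block is treated in the same way using \eqref{eq:CSh}. The other blocks are adjoints of these.
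\end{proof}

\section{Estimates of the error terms}\label{sec:errors}

In this section $\Psi$ is a normalized state with $\langle\Psi,H\Psi\rangle\le0$, and $\langle\cdot\rangle$ is the expectation in $\Psi$. We assume that $Z$ is large depending on the parameters. Filling hydrogen levels shows that $H-Z\dG(|x|^{-1})\ge-CZ^{7/3}$, so
\begin{equation}\label{eq:apriori}
\langle\dG(|x|^{-1})\rangle\lesssim Z^{4/3}.
\end{equation}

\begin{lemma}[Balls that are not main]\label{lem:notmain}
\[
\int_{\rm not\ main}\langle\cN(g_B)\rangle\,dm\ge-C(\eps^{-2}+L^2)Z-C\eps^{-1}Z^{-1/3}\langle H_0\rangle .
\]
\end{lemma}

\begin{proof}
For $r>\eps\ell_0$ we drop the square in \eqref{eq:N2}. The diagonal blocks of $g(Q-P)g$ are bounded by $n(g^2;1)$. To the block $(PgQ)(gQ)-(Pg)(PgQ)$ we apply \eqref{eq:CSp} and \eqref{eq:CSh}. Thus
\[
\cN(g)\ge-C\|QgP\|_2^2-Cn(g^2;1).
\]
Since $\int_{r>\eps\ell_0}g_B^2\,dm\lesssim(\eps\ell_0)^{-1}$, Lemma~\ref{lem:global} gives the claim for these balls.

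For the other balls we use \eqref{eq:N1}. As $\dG(g)^2\ge\dG(g^2)$, $gPg\ge0$, and $(\Tr gP)^2\ge\Tr(gPgP)$, we have $\cN(g)\ge-2\Tr(gP)\dG(g)$. The far balls thus contribute at least $-CZ^{1/3}\dG(\chi)$, where $\chi=\one_{|x|\ge\ell_*/2}$. Here
\[
\dG(\chi)\le2\dG(P\chi P)+2\dG(Q\chi Q)\lesssim Z^{1/2}+n_+,
\]
and Lemma~\ref{lem:global} applies again.

A near ball with $r\le L/\theta$ has $r/\ell\lesssim L\ell_0$, so $k(x)\asymp k$ on it. These balls contribute at least $-\dG(U)$ with
\[
U\lesssim k^3L^2\theta^{-2}=L^2k/k_0\lesssim L^2(1+\ell_0/|x|).
\]
By \eqref{eq:apriori}, $\langle\dG(U)\rangle\lesssim L^2Z$.
\end{proof}

\begin{lemma}[The levels near the Fermi level]\label{lem:low}
There is a function $o_R(\delta)$, tending to $0$ as $\delta\to0$ for fixed $R$, such that
\[
\int_{\rm main}\cL_B\,dm\le\big(CR^{-1}+o_R(\delta)\big)Z\log Z,\qquad
\int_{\rm main}n(g_B;1-\Pi^0)\,dm\lesssim\frac{H_0}{L\delta}.
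\]
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:ball}(a) with $\eta=\theta$. A zone contributes to the first integral at most
\[
C\ell^3(w\theta)^2\int_0^{\ell_0}\min\{rk^{-2},r^3\}\,\frac{dr}{r^2}\lesssim\ell^3w^2\ell_0^{-2}\log Z\lesssim\min\{\lambda,\lambda^{-1}\}Z\log Z .
\]
The zones outside the bulk therefore give $CR^{-1}Z\log Z$. By \eqref{con}, the main balls of the bulk zones lie in $\ell_0X$ for a compact $X\subset\R^3\setminus\{0\}$ depending only on $R$. For them Theorem~\ref{thm:few} improves the bound on $\Tr(g_B\Pi^0)$ by a factor $o_R(\delta)$.

A zone contributes to the second integral at most $CL^{-1}\theta\,n(1;1-\Pi_{\delta\theta})$. The values of $\theta$ vary geometrically from zone to zone, so $\sum_\ell\theta\,\one(e>\delta\theta)\lesssim e/\delta$.
\end{proof}

For a main ball we put $\eta_B=\max\{\eta_*,\theta\}$ and
\begin{equation}\label{eq:b}
b_B=(1-\Pi_{\eta_B})Qg_BP(1-\Pi_{\eta_B}),\qquad A_B''=\dG(b_B^*),\qquad A_B'=A_B-A_B'' .
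\end{equation}

\begin{lemma}[Kinetic estimate]\label{lem:kin}
Consider the main balls in a cell, and let $s=r/\ell_0$. Then
\[
\int\big(\|A_B\Psi\|^2+\|A_B''\Psi\|^2\big)dm\lesssim c_{\ell,r}\langle H_0\rangle,\qquad
c_{\ell,r}=\delta^{-1}r^2w\log(2+\lambda^3s^{-4}).
\]
The sum of $c_{\ell,r}$ over all cells containing main balls is at most $C\delta^{-1}\eps^{1/2}$.
\end{lemma}

\begin{proof}
Let $\eta_j=2^j\delta\theta$, and let $J\ge1$ be minimal with $\eta_J\ge k^2$. Put $\Sigma_j=\one(\eta_{j-1}<e\le\eta_j)$ for $1\le j<J$ and $\Sigma_J=\one(e>\eta_{J-1})$. We sort the terms of $y$ by the excitation of highest energy. That is, $y=\sum_{j=1}^J(y_j^++y_j^-)$ with
\[
y_j^+=\Big(\Pi^0+P\sum_{i\le j}\Sigma_i\Big)gQ\Sigma_j,\qquad
y_j^-=P\Sigma_jg\Big(\Pi^0+Q\sum_{i<j}\Sigma_i\Big).
\]
By Lemma~\ref{lem:ball}(a,b), both projections in parentheses have trace at most $Cr^3w\eta_j/\delta$ against $g$. We split $g=g^{1/2}g^{1/2}$ and apply \eqref{eq:CSp}, \eqref{eq:CSh}, and \eqref{eq:cell}. With $h_j=\langle n(e;\Sigma_j)\rangle$ this gives
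\[
\int\|\dG(y_j^\pm)\Psi\|^2dm\lesssim\delta^{-1}r^2w\,\eta_j\langle n(1;\Sigma_j)\rangle\lesssim\delta^{-1}r^2w\,h_j .
\]
We may instead factor $y_j^+=y_j^+\cdot Q\Sigma_j$ and $y_j^-=P\Sigma_j\cdot y_j^-$. By Lemma~\ref{lem:ball}(a,d),
\begin{equation}\label{eq:yHS}
\int\|y\|_2^2\,dm\le\int\big(\|QgP\|_2^2+2\Tr g\Pi^0\big)dm\lesssim\ell^3kw\,r^{-2},
\end{equation}
so the same integral is also at most $C\ell^3kw\,r^{-2}h_j/\eta_j$. The sum over $j$ of the smaller of the two coefficients is at most $Cc_{\ell,r}$. The triangle and Cauchy--Schwarz inequalities in $j$ now prove the bound for $A_B$. The additional projections in $A_B''$ do not affect the argument.

Finally, $r^2w\asymp s^2\min\{\lambda^{-1},\lambda^{-2}\}$, and the sum is over dyadic $s\lesssim\eps$ and $\lambda\gtrsim s$. It is at most $C\delta^{-1}\eps\log(1/\eps)$.
\end{proof}

\begin{lemma}\label{lem:pairs}
\[
\int_{\rm main}\big|\langle A_B^2-A_B''^2\rangle\big|\,dm\le\Big(\frac\gamma8+C\frac{\eps^{1/2}}\delta\Big)\langle H_0\rangle+\frac C{\gamma\delta}Z(\log\log Z)^3 .
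\]
\end{lemma}

\begin{proof}
Let $y'=y-b_B^*$. Then $y'b_B^*=b_B^*y'=0$, so $A'$ and $A''$ commute and $A^2-A''^2=A'(A+A'')$. Moreover,
\[
\|A'^*\Psi\|^2=\|A'\Psi\|^2+\langle\dG([y',y'^*])\rangle\le\|A'\Psi\|^2+\|y'\|_2^2 .
\]
Every block of $y'$ has a factor $\Pi_{\eta_B}$ on one side. Hence $\|y'\|_2^2\lesssim r^3w\eta_B$ by Lemma~\ref{lem:ball}(a) if $\eta_B\le k^2$. If $\eta_B>k^2$ the same bound follows from $\|y\|_2^2\le\Tr gP+2\Tr g\Pi^0$. Together with \eqref{eq:yHS} we get, in each cell,
\[
\int\|y'\|_2^2\,dm\lesssim\ell^3kw\,r^{-2}\min\{1,s\eta_B/\theta\},\qquad \eta_B/\theta\lesssim(1+\lambda^2)\log^2Z .
\]
By Lemma~\ref{lem:kin}, the contribution of the cell is at most a constant times
\[
c_{\ell,r}\langle H_0\rangle+\Big(\delta^{-1}S_\ell\log(2+\lambda^3s^{-4})\min\{1,s\eta_B/\theta\}\Big)^{1/2}\langle H_0\rangle^{1/2}.
\]
Summed over $r$, the last term is at most
$C(\delta^{-1}S_\ell\langle H_0\rangle)^{1/2}(\log(2+\lambda)+\log\log Z)^{3/2}$.
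We sum over $\ell$ using \eqref{eq:scales} and apply Young's inequality.
\end{proof}

\section{The second order energy}\label{sec:second}

We consider two families of pair functions $b_B$, both given by the first formula in \eqref{eq:b}:
\begin{enumerate}
\item[(i)] $B$ runs over the main balls and $\eta_B=\max\{\eta_*,\theta\}$;
\item[(ii)] $B$ runs over all balls and $\eta_B=\eta_*$.
\end{enumerate}
In either case we define
\begin{equation}\label{eq:E2}
\Phi=\frac12\int\dG(b_B)^2\Omega\,dm,\qquad E_2=\langle\Phi,H_0^{-1}\Phi\rangle=\int_0^\infty\|e^{-tH_0/2}\Phi\|^2dt .
\end{equation}

\begin{theorem}\label{thm:E2}
For both families, $E_2=(A_{\rm c}+o(1))Z\log Z$ as $Z\to\infty$.
\end{theorem}

The map $b\otimes b'\mapsto\dG(b)\dG(b')\Omega$ is bounded and intertwines $\cD_1+\cD_2$ with $H_0$. For upper bounds it is therefore enough to study $\W=\int b_B\otimes b_B\,dm$. We write
\[
\W_t=e^{-t(\cD_1+\cD_2)/2}\W,\qquad\tn\W^2=\int_0^\infty\|\W_t\|^2dt .
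\]

\begin{lemma}\label{lem:tensor}
Let $\W^{\ell,r}$ be the contribution to $\W$ from any set of balls in one cell. If $r\le1/k$, then $\tn{\W^{\ell,r}}^2\lesssim krS_\ell$. If $r>1/k$, then
\begin{equation}\label{eq:tensor}
t\|\W_t^{\ell,r}\|^2\lesssim S_\ell\min\Big\{\frac r{kt},\frac{kt}r\Big\}^{1/2}.
\end{equation}
The balls that are not near contribute $O(Z^{1/2})$ to $\tn\W$. All of this also holds for $\int b_B\otimes\overline{b_B}\,dm$.
\end{lemma}

\begin{proof}
For any two families we have
\[
\Big\|\int b_B\otimes b_B'\,dm\Big\|^2\le\|G'\|\int\|b_B\|_2^2\,dm,
\]
where $G'$ is the Gram operator of $(b_B')$ on $L^2(dm)$.

Take $b'_B=\one(\cD\le2\eta)b_B$ in a cell, with $\eta\gtrsim\eta_*$. For $f=\int\alpha(B)g_B\,dm$ we have $|f|^2\lesssim r^{-1}\int|\alpha|^2g_B\,dm$ by \eqref{eq:cell}. Since $\eta_B$ is constant on the cell, Lemma~\ref{lem:ball}(b) gives
\[
\Big\|\int\alpha\,b_B'\,dm\Big\|_2^2\le\|fP\Pi_{2\eta}\|_2^2\lesssim r^2w\hat\eta\|\alpha\|^2 .
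\]
If $\eta<\cD_1+\cD_2\le2\eta$, then both pair energies are at most $2\eta$ and one of them exceeds $\eta/2$. Hence Lemma~\ref{lem:ball}(b,c) yields
\[
\|\one(\eta<\cD_1+\cD_2\le2\eta)\W^{\ell,r}\|^2\lesssim\ell^3rw^2\hat\eta^2 ,
\]
with an additional factor $\min\{1,(k/r\eta)^2\}$ if $r>1/k$. For $r\le1/k$ we divide by $\eta$ and sum over dyadic $\eta$. For $r>1/k$ the bound is at most $CS_\ell\eta\min\{r\eta/k,k/r\eta\}^{1/2}$. We multiply by $te^{-t\eta}$ and sum to get \eqref{eq:tensor}.

The balls with $r>\ell_0$ contribute at most $\int\|b_B\|_2^2\,dm\lesssim Z$ to $\|\W\|$, by Lemma~\ref{lem:global}. For the far balls with radius in $(r/2,r]$ we have $\|G'\|\lesssim r^2Z$ and $\int\|b_B\|_2^2\,dm\lesssim r^{-1}Z^{1/2}$. Summed over $r\le\ell_0$, they contribute $O(Z^{7/12})$. Finally, $\tn\W^2\le\|\W\|^2/\eta_*$ holds for every part of $\W$. Complex conjugation changes none of these bounds.
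\end{proof}

Let $\alpha_r(t)=\min\{r/kt,kt/r\}^{1/4}$. Then $\sum_r\alpha_r(t)\lesssim1$ and $\int\alpha_r(t)\,dt/t\lesssim1$. So \eqref{eq:tensor} shows that any $n$ cells of one zone with $r>1/k$ satisfy
\begin{equation}\label{eq:ncells}
\tn{\textstyle\sum_r\W^{\ell,r}}^2\lesssim nS_\ell .
\end{equation}
If at each time $t$ we keep only the radii with $r/kt\notin[M^{-1},M]$, we gain a factor $M^{-1/2}$. Summing over the zones we find in particular
\begin{equation}\label{eq:Wtotal}
\tn\W^2+\tn{\textstyle\int b_B\otimes\overline{b_B}\,dm}^2\lesssim Z\log Z .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:E2}]
\emph{Reductions.} In this proof $R$ is an arbitrary large power of $2$, unrelated to \eqref{con}. By \eqref{eq:scales} and \eqref{eq:ncells}, discarding all balls outside the bulk zones changes $E_2^{1/2}$ by at most $CR^{-1/4}(Z\log Z)^{1/2}$. In the bulk zones we may also discard the radii outside
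\[
I=[k_0^{-1}\log Z,\ \ell_0\log^{-3}Z],
\]
at a cost $O_R((Z\log\log Z)^{1/2})$. For large $Z$, the two families agree on the remaining balls, and $\eta_B=\eta_*$.

Next, at time $t$ we keep only the radii in $I_t=[k_0t/M,Mk_0t]$. This costs at most $C_RM^{-1/4}(Z\log Z)^{1/2}$. The times for which $I_t$ contains an endpoint of $I$ contribute $O_{R,M}(Z)$ to $E_2$. The times with $I_t\subset I$ form an interval of logarithmic length $(\frac13+o(1))\log Z$. Let $\Phi_t$ be what is left of $e^{-tH_0/2}\Phi$ for such $t$. It suffices to show that
\begin{equation}\label{eq:toshow}
t\|\Phi_t\|^2/Z\to c_{R,M}\ \text{ uniformly in }t,\qquad\lim_{R\to\infty}\lim_{M\to\infty}c_{R,M}=3A_{\rm c}.
\end{equation}
We put $r_t=k_0t$ and $\eta=1/t$, and constants may now depend on $R$ and $M$. Note that $\eta$ satisfies the hypotheses of Theorem~\ref{thm:weyl} and that $\eta_*/\eta\to0$.

With $\beta_B=e^{-t\cD/2}b_B$, Wick's rule gives
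\begin{equation}\label{eq:wick}
\|\Phi_t\|^2=\frac12\iint\Big[\big(\Tr\beta_B^*\beta_{B'}\big)^2-\Tr\big((\beta_B^*\beta_{B'})^2\big)\Big]dm\,dm' .
\end{equation}

\emph{The exchange term.} By Lemma~\ref{lem:ball}(d), the second term is at most
\[
\iint\|\beta_B^*\beta_{B'}\|_2^2\,dm\,dm'\le\Big\|\int\beta_{B'}\beta_{B'}^*\,dm'\Big\|\int\|\beta_B\|_2^2\,dm\lesssim\frac1{r_t}\cdot\frac{Z\ell_0^2}{r_t^2}.
\]
Multiplied by $t$ this is $Z(k_0r_t)^{-2}=o(Z)$.

\emph{The direct term.} Let $V_t(x,x')=\int g_B(x)g_B(x')\,dm$, integrated over the balls that were kept. Let $P_t$ and $Q_t$ be the restrictions of $e^{-te}\one(e>\eta_*)$ to $P\fh$ and $Q\fh$, and put $\Gamma(x,y)={\rm tr}_{\C^2}Q_t(x,y)P_t(y,x)$. The first term in \eqref{eq:wick} is
\begin{equation}\label{eq:direct}
\frac12\iint V_t(x,x')\Big[\iint\Gamma(x,y)\Gamma(x',y')V_t(y,y')\,dy\,dy'\Big]dx\,dx' .
\end{equation}
We apply Theorem~\ref{thm:weyl} with $F_1(s)=\one_{s>0}e^{-s}$ and $F_2(s)=\one_{s<0}e^{s}$. The cutoff at $\eta_*$ is negligible, by the same theorem applied to the characteristic function of a short interval. For fixed $r_t\xi$ we obtain
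\[
\int\Gamma(x,y)e^{i\xi\cdot(y-x)}dy=\widehat\Gamma_\kappa(\xi)+o(k_0\eta),\qquad
\widehat\Gamma_\kappa(\xi)=\frac{\kappa^2|\xi|}{2\pi^2}\int_0^1ue^{-t\kappa|\xi|u}du .
\]
By Lemma~\ref{lem:HF}(d) we may take $\kappa=(2\phi^\TF(x))^{1/2}$ here.

Now use $(y-x)/r_t$ as the variable and divide by $k_0\eta$. Theorem~\ref{thm:weyl} with $F_1=F_2$ and L\'evy's continuity theorem show that the measures $|P_t(y,x)|^2dy$ and $|Q_t(y,x)|^2dy$ are bounded and tight. They dominate $|\Gamma(x,y)|\,dy$. Hence $\Gamma(x,y)\,dy$ converges weakly to the measure with Fourier transform $\widehat\Gamma_\kappa$.

The function $V_t$ is bounded by $C/r_t$ and vanishes unless $|x-x'|\lesssim r_t$. Outside a layer of width $o(\ell_0)$ around the boundary of the shell $X_R=\{\ell_0/2R<|x|\le R\ell_0\}$, it equals $\one_{X_R}(x)\,r_t^{-1}v_M((x-x')/r_t)$. Here $v_M$ is a fixed continuous function of compact support, and $0\le\widehat v_M(\xi)\uparrow4\pi|\xi|^{-2}$ as $M\to\infty$.

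We apply dominated convergence in the variables $x/\ell_0$ and $(x-x')/r_t$. It shows that $t/Z$ times \eqref{eq:direct} converges to a number $c_{R,M}$. This holds along every sequence of admissible $t$, hence uniformly. By monotone convergence,
\[
\lim_{M\to\infty}c_{R,M}=\frac1Z\int_{X_R}\frac t2\int\frac{(4\pi)^2}{|\xi|^4}\,\widehat\Gamma_{\kappa(x)}(\xi)^2\frac{d\xi}{(2\pi)^3}\,dx
=\frac1Z\int_{X_R}\frac{\kappa(x)^3}{\pi^4}dx\int_0^1\!\!\int_0^1\frac{uu'}{u+u'}\,du\,du' .
\]
The last double integral equals $\frac23(1-\log2)$, and $\kappa^3=3\pi^2\rho^\TF$. As $R\to\infty$ we get $2(1-\log2)/\pi^2=3A_{\rm c}$, which proves \eqref{eq:toshow}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Lower bound.} Since $E(Z)<0$, it suffices to consider states $\Psi$ as in Section~\ref{sec:errors}. Let $\Phi$ and $E_2$ refer to family (i). The operator $\frac12\int_{\rm main}(A_B''^*)^2dm$ is the quartic creation operator $c^*(\Phi)$ of Appendix~\ref{app:square}. We insert Lemma~\ref{lem:split} in \eqref{eq:H}, drop the square, and apply Lemmas~\ref{lem:notmain}--\ref{lem:pairs}. Using \eqref{con} we find, for large $Z$,
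\begin{align*}
\langle H\rangle-E^\HF(Z)\ge{}&\big\langle(1-\gamma)H_0+c^*(\Phi)+c(\Phi)\big\rangle+\frac\gamma2\langle H_0\rangle\\
&-C\big(R^{-1}+o_R(\delta)\big)Z\log Z-o(Z\log Z).
\end{align*}
By Theorem~\ref{thm:square}, the first term is at least $-(1-\gamma)^{-1}E_2(1+3\langle H_0\rangle/\eta_*)$. Theorem~\ref{thm:E2} gives $E_2/\eta_*\to0$, so the part containing $\langle H_0\rangle$ is absorbed by $\frac\gamma2\langle H_0\rangle$. Therefore
\[
\liminf_{Z\to\infty}\frac{E(Z)-E^\HF(Z)}{Z\log Z}\ge-\frac{A_{\rm c}}{1-\gamma}-C\big(R^{-1}+o_R(\delta)\big).
\]
We let $\delta\to0$, then $R\to\infty$, and then $\gamma\to0$.

\emph{Upper bound.} Let now $\Phi$ and $E_2$ refer to family (ii), and put $\Xi=H_0^{-1}\Phi$. The vector $\Phi$ is the part of $(H-E^\HF)\Omega$ in which all four excitations have energy above $\eta_*$. By \eqref{eq:H},
\[
\langle\Omega-\Xi,(H-E^\HF)(\Omega-\Xi)\rangle=-E_2+\frac12\int\langle\Xi,\cN(g_B)\Xi\rangle\,dm .
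\]
Moreover, $\|\Omega-\Xi\|^2=1+\|\Xi\|^2\le1+E_2/\eta_*\to1$. Since $\langle\Xi,H_0\Xi\rangle=E_2$, it remains to bound the integral from above by $o(1)\langle\Xi,H_0\Xi\rangle$.

Only the terms of $\cN$ that conserve the number of excitations contribute. They are the Coulomb repulsion of the two particles, that of the two holes, the attraction between particles and holes, and the term $\int\|\dG(b_B^*)\Xi\|^2dm$. We drop the attraction.

From $\phi\le Z/|x|$ and $\|K\|\lesssim Z$ we get $-\Delta\lesssim e+Z^2$. Hence
\[
|x-y|^{-1}\le Z-Z^{-1}\Delta_x\lesssim Z+Z^{-1}e .
\]
For excitations with $e>\eta_*$ this is $o(1)e$, which takes care of the repulsion.

The last term acts on each particle-hole pair as $\mathcal R=\int|b_B\rangle\langle b_B|\,dm$. On the pairs in question $(\cD_1\cD_2)^{-1}\le\eta_*^{-1}(\cD_1+\cD_2)^{-1}$. Thus by \eqref{eq:Wtotal},
\[
\|\cD^{-1/2}\mathcal R\cD^{-1/2}\|_2^2\le\eta_*^{-1}\tn{\textstyle\int b_B\otimes\overline{b_B}\,dm}^2\lesssim\frac1{\log Z}.
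\]
So $\mathcal R\le o(1)\cD$. We conclude that $E(Z)\le E^\HF(Z)-(1-o(1))E_2$, and Theorem~\ref{thm:E2} completes the proof.
\end{proof}

\appendix

\section{A square for the kinetic energy}\label{app:square}

For a vector $f$ with $n$ excitations, let $c^*(f)$ be the polynomial of degree $n$ in the creation operators of excitations with $c^*(f)\Omega=f$. Let $c(f)$ be its adjoint. The use of anticommutators to lower the degree in a sum of squares, as in the next proof, is found in \cite{Ha,CHN2,GHNS}.

\begin{theorem}\label{thm:square}
Let $\Phi$ have four excitations, all in $\Ran\one(e>\eta_*)$. Then for $\tau>0$,
\[
\tau H_0+c^*(\Phi)+c(\Phi)\ge-\tau^{-1}\langle\Phi,H_0^{-1}\Phi\rangle\,(1+3H_0/\eta_*).
\]
\end{theorem}

\begin{proof}
By scaling we may take $\tau=1$. We approximate $e$ from below by a step function of $e$. We may thus assume that $\Ran\one(e>\eta_*)$ has an orthonormal basis of modes $\alpha$ with energies $e_\alpha\ge\eta_*$ and annihilation operators $c_\alpha$. By another approximation, only finitely many modes occur in $\Phi$.

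Let $\Xi=H_0^{-1}\Phi$ and $T_\alpha=[c_\alpha,c^*(\Xi)]=c^*(c_\alpha\Xi)$. Then $\sum e_\alpha c_\alpha^*T_\alpha=[H_0,c^*(\Xi)]=c^*(\Phi)$. Therefore
\[
0\le\sum_\alpha e_\alpha(c_\alpha+T_\alpha)^*(c_\alpha+T_\alpha)\le H_0+c^*(\Phi)+c(\Phi)+\sum_\alpha e_\alpha\{T_\alpha^*,T_\alpha\}.
\]
For $f$ with three excitations the terms of degree six cancel in the anticommutator, and Wick's theorem gives
\[
\{c(f),c^*(f)\}=\|f\|^2-\frac12\sum_{\beta,\beta'}c^*(c_{\beta'}c_\beta f)\,c(c_{\beta'}c_\beta f)+\sum_\beta c^*(c_\beta f)\,c(c_\beta f).
\]
The second term is negative. For $f'$ with two excitations, the argument leading to \eqref{eq:CSp} gives
\[
c^*(f')c(f')\le\|f'\|^2\sum_\alpha c_\alpha^*c_\alpha\le\|f'\|^2H_0/\eta_* .
\]
It remains to note that $\sum_\beta\|c_\beta f\|^2=3\|f\|^2$ and $\sum_\alpha e_\alpha\|c_\alpha\Xi\|^2=\langle\Phi,H_0^{-1}\Phi\rangle$.
\end{proof}

\section{Estimates on the Hartree--Fock operator}\label{app:HF}

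\begin{proof}[Proof of Lemma~\ref{lem:HF}]
Theorem~\ref{thm:solovej} and $\phi\le Z/|x|$ give $\phi_+\lesssim k^2+Z|x|^{-1}\one_{|x|\le1/Z}$. Since $1/k(x)\le\max\{|x|,1/Z\}$, we have $k(y)\asymp k(x)$ for $|x-y|\le1/(2k(x))$.

(a) The orbitals $u_i$ are bounded, so $S=\max\{1,\sup\rho/k^3\}$ is finite. We have $|P(x,y)|^2\le\rho(x)\rho(y)$ and $\int|P(x,y)|^2dy=\rho(x)$. Splitting the integral at $|x-y|=(2S^{1/3}k(x))^{-1}$ gives
\begin{equation}\label{eq:ex}
\int\frac{|P(x,y)|^2}{|x-y|^j}\,dy\lesssim\big(S^{1/3}k(x)\big)^j\rho(x),\qquad j=1,2 .
\end{equation}
Let $\tau=\sum|\nabla u_i|^2$. The eigenvalue equations imply
\begin{equation}\label{eq:sub}
-\Delta\rho+2\tau+4|\mu|\rho\le4\phi\rho+CS^{1/3}k\rho .
\end{equation}
Suppose $S>1$. Choose $x$ with $\rho(x)\ge\frac12Sk^3$, where $k=k(x)$. Let $d=cS^{-1/6}/k$ with a small universal $c$. By \eqref{eq:sub},
\[
\int_{B(x,d)}\frac{(-\Delta\rho)_+(y)}{|x-y|}\,dy\lesssim cSk^3 .
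\]
Hence the mean of $\rho$ over $B(x,d)$ is at least $\frac14Sk^3$. Next we test \eqref{eq:sub} with $\chi^2$, where $\chi$ is a cutoff to $B(x,2d)$, and obtain $\int\chi^2\tau\lesssim Sk^3d$. The Lieb--Thirring inequality \cite{LT} for $\chi P\chi$ now yields $d^3(Sk^3)^{5/3}\lesssim Sk^3d$. This says $c^2S^{1/3}\lesssim1$, so $S\lesssim1$.

(b) The first bound is \eqref{eq:ex}. For the second, write $K=\int g_BPg_B\,dm$ and let $d=1/(4k(\ell))$. The balls with $r\ge d$ give an operator of norm at most $C/d$. For $|x|\ge\ell$ the others give a kernel bounded by $Ck(\ell)^3|x-y|^{-1}\one_{|x-y|\le2d}$, and Schur's test applies.

(c) By Newton's theorem and neutrality, the mean of $\phi$ over the sphere $|x|=\ell$ equals $\int_{|y|>\ell}\rho(y)(\ell^{-1}-|y|^{-1})dy$. By Theorem~\ref{thm:solovej} it is $\asymp\ell^{-4}$ if $\ell\ge\ell_0$ and $\ell$ is smaller than a universal constant. Hence $\int_{|y|>\ell}\rho\asymp\ell^{-3}$ for $2\ell_0\le\ell\le Z^{-1/10}$, which gives the first claim. Take $\ell=Z^{-1/10}$, and test \eqref{eq:sub} with a cutoff that is $0$ for $|x|\le\ell/2$ and $1$ for $|x|\ge\ell$. We get $|\mu|\lesssim\ell^{-2}+\ell^{-4}+Z^{1/3}\lesssim Z^{2/5}$.

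(d) Let $\phi_\rho=\rho*|x|^{-1}$. From (a) and $\int\rho=Z$ we find
\begin{equation}\label{eq:phirho}
\phi_\rho(x)+|x||\nabla\phi_\rho(x)|\lesssim Z^{4/3}\qquad\text{for }|x|\le4\ell_0 .
\end{equation}
With (c) this gives $\phi+\mu\asymp k^2$ for $|x|\le c\ell_0$. For $c\ell_0\le|x|\le20\ell_*$ the same follows from Theorem~\ref{thm:solovej} and (c). Since $\Delta\phi=4\pi\rho$ away from $0$, the interior gradient estimate gives $|\nabla\phi|\lesssim k^2/|x|+|x|k^3\lesssim k^2/|x|$. The rescaled potentials converge locally uniformly by Theorem~\ref{thm:solovej}. Their Laplacians are locally bounded, so the gradients converge as well.
\end{proof}

We next record an identity of Rellich--Morawetz type. Identities of this kind are classical in scattering theory, see \cite{Mo,PV}. Let $V$ be real and Lipschitz, let $q\in\C$ with $\im q\ge0$, and suppose that
\[
\big(-\tfrac12\Delta-\tfrac12q^2-V\big)f=F\quad\text{away from the origin.}
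\]
Put $u(s,\omega)=sf(s\omega)$ and $v=\partial_su-iqu$. With norms and integrals taken over $\omega\in S^2$, define
\[
\mathcal E(s)=\|v\|^2-s^{-2}\|\nabla_\omega u\|^2+2\int V|u|^2 .
\]
The equation reads $\partial_sv=-iqv-s^{-2}\Delta_\omega u-2Vu-2sF$. It follows that
\begin{equation}\label{eq:radial}
\begin{split}
\mathcal E'(s)={}&2s^{-3}\|\nabla_\omega u\|^2+2\im q\,\big(\|v\|^2+s^{-2}\|\nabla_\omega u\|^2\big)\\
&+2\int(\partial_sV-2V\im q)|u|^2-4\re\langle v,sF\rangle .
\end{split}
\end{equation}
We use the integrated form of \eqref{eq:radial} for $f\in H^2+\C\,e^{-|y|}/|y|$, to which it extends by density from $C_0^\infty+\C\,e^{-|y|}/|y|$. For such $f$, the values $u(0)$ and $v(0)$ do not depend on $\omega$, and $\mathcal E(0)=4\pi|v(0)|^2+8\pi V(0)|u(0)|^2$.

\begin{proof}[Proof of Lemma~\ref{lem:window}]
Let $\psi\in\Ran\Pi_\eta$ be normalized. For a real cutoff $\chi$ we have the Caccioppoli inequality
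\begin{equation}\label{eq:cacc}
\|\nabla(\chi\psi)\|^2\le2\int\chi^2\phi|\psi|^2+\|\psi\nabla\chi\|^2+2\|\chi^2\psi\|\big(\eta+\|\one_{\supp\chi}K\|\big).
\end{equation}
The function $f=\chi\psi$ solves $(-\frac12\Delta-\phi-\mu)f=F$ with
\[
F=\chi(h-\mu+K)\psi-\tfrac12[\Delta,\chi]\psi .
\]

\emph{Proof of \eqref{eq:virial}.} Let $\ell=\min\{\ell_0,Z/\eta\}$, and let $\chi$ be a cutoff to $B(0,2\ell)$ which is $1$ on $B(0,\ell)$. We apply \eqref{eq:cacc} to $|x|\chi$ and to a cutoff to the annulus $|x|\asymp\ell$. This gives
\[
\||x|\nabla f\|\lesssim(Z\ell)^{1/2}\le Z^{1/3},\qquad\|F\|\lesssim\eta+Z+Z^{1/2}\ell^{-3/2}\lesssim\eta .
\]
Testing the equation with $x\cdot\nabla f+\frac12f$ removes the kinetic term and leaves
\[
\frac12\int\big(2\phi+2\mu+x\cdot\nabla\phi\big)|f|^2=\re\langle F,x\cdot\nabla f+\tfrac12f\rangle\lesssim Z^{1/3}\eta .
\]
By \eqref{eq:phirho}, the function in parentheses is $Z/|x|+O(Z^{4/3})$. Hence $\int|f|^2/|x|\lesssim\eta/k_0$. Outside $B(0,\ell)$ we use $1/\ell\lesssim\eta/k_0$.

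\emph{Proof of \eqref{eq:window} for $|x|\ge1/Z$.} Write $k=k(x)$. Let $\mathsf m=\min\{1,|x|\eta/k_0\}$ if $|x|\le\ell_0$, and $\mathsf m=1$ otherwise. By \eqref{eq:virial}, the mass of $\psi$ in $B(x,|x|/2)$ is at most $C\mathsf m$. Also $\eta+k\lesssim k^2\mathsf m$ and $k\lesssim\eta$. Let $\chi$ be a cutoff to $B(x,|x|/4)$ which is $1$ on $B(x,|x|/8)$. By \eqref{eq:cacc} and Lemma~\ref{lem:HF},
\[
\|\nabla f\|\lesssim k\mathsf m^{1/2},\qquad\|F\|\lesssim\eta+k\mathsf m^{1/2}/|x| ,
\]
and therefore
\[
\Theta:=2\int|\nabla\phi||f|^2+4\|\nabla f\|\|F\|\lesssim\frac{k^2\mathsf m}{|x|}+k\eta\lesssim w(x)\eta .
\]
We integrate \eqref{eq:radial}, centered at $x$, with $q=0$ and $V=\phi+\mu$ on $\supp\chi$. Since $\int\|\partial_su\|^2ds=\|\partial_sf\|^2$, we obtain
\[
4\pi|f(x)|^2+2\int_0^\infty s^{-3}\|\nabla_\omega u\|^2ds\le\Theta,\qquad\mathcal E(s)\le\Theta\ \text{ for all }s .
\]
The first inequality proves the bound on $\nu_\eta(x)$, because $\nu_\eta(x)\le2\sup_\psi|\psi(x)|^2$. Integrating the second over $0<s<r$ and using the first gives
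\[
2\int_{B(x,r)}(\phi+\mu)|f|^2\le\tfrac32r\Theta .
\]
Since $\phi+\mu\gtrsim k^2$ on this ball, the second bound in \eqref{eq:window} follows.

\emph{The case $|x|\le1/Z$.} Let $\chi$ be a cutoff to $B(0,2/Z)$ which is $1$ on $B(0,1/Z)$, and let $\mathsf m=\eta/(Zk_0)$. By \eqref{eq:virial}, \eqref{eq:cacc}, and Hardy's inequality, we have $\|f\|^2\lesssim\mathsf m$ and $\|\Delta f\|^2\lesssim Z^4\mathsf m$. Hence $\|f\|_\infty^2\lesssim Z^3\mathsf m=w(x)\eta$.
\end{proof}

\section{The spectrum near the Fermi level}\label{app:weyl}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
We move $x$ to the origin and measure lengths in units of $1/\kappa$ and energies in units of $\kappa^2$. Then $\eta$ becomes $\eta'=\eta/\kappa^2\to0$. The potential $\phi+\mu$ becomes $\frac12+V$, with $V(0)=0$ and $|\nabla V|\le\Lambda:=CZ^{-1/3}=o(\eta')$ on a ball of radius $c/\Lambda$. The letter $p$ stands for $-i\nabla$.

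\emph{Step 1: a model operator.} Let $\varrho=(\eta'\Lambda)^{-1/2}$, so that $\eta'\varrho\to\infty$ and $\Lambda\varrho\to0$. We cut $V$ off smoothly outside $B(0,\varrho)$. Then $\|\nabla V\|_\infty\lesssim\Lambda$ and $\|V\|_\infty\to0$. Put
\[
\tilde h=-\tfrac12\Delta-\tfrac12-V,\qquad G_\zeta=(\tilde h-\eta'\zeta)^{-1}\delta_0,\qquad\zeta\in\C\setminus\R\text{ fixed}.
\]
Let $\chi$ be a cutoff to $B(0,\varrho)$ which is $1$ on $B(0,\varrho/2)$. By Caccioppoli's inequality, $\|[\Delta,\chi]G_\zeta\|\lesssim\varrho^{-1}\|G_\zeta\|$. In the new units $\|K\chi\|\lesssim1/\kappa$. Both $\varrho^{-1}$ and $1/\kappa$ are $o(\eta')$. The resolvent equation thus shows that $G_\zeta\sigma$ and $(h-\mu-\eta'\zeta)^{-1}\delta_0\sigma$ both differ from $\chi G_\zeta\sigma$ by $o(\|G_\zeta\|)$ in $L^2$. We may therefore work with $G_\zeta$.

\emph{Step 2: no waves return to the origin.} Let $\im\zeta>0$ and $q=(1+2\eta'\zeta)^{1/2}$. We apply \eqref{eq:radial} to $f=G_\zeta$, for which $F=0$ and $u(0)=1/2\pi$. This gives
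\[
4\pi|v(0)|^2+2\int_0^\infty s^{-3}\|\nabla_\omega u\|^2ds\lesssim(\Lambda+\eta'\|V\|_\infty)\|G_\zeta\|^2=o(\eta')\|G_\zeta\|^2 .
\]
The resolvent identity, evaluated at the origin, gives
\[
\eta'\im\zeta\,\|G_\zeta\|^2=\im\partial_su(0)=\im v(0)+\re q/2\pi .
\]
Together these show that
\begin{equation}\label{eq:radiation}
v(0)\to0,\qquad\int_0^\infty s^{-3}\|\nabla_\omega u\|^2ds\to0,\qquad\eta'\|G_\zeta\|^2\to\frac1{2\pi\im\zeta}.
\end{equation}
By Poincar\'e's inequality on $S^2$, the non-radial part of $G_\zeta$ tends to $0$ in $L^2(|y|^{-3}dy)$.

The spherical means, denoted by a subscript $0$, satisfy $v_0'=-iqv_0-2(Vu)_0$. Here
\[
\int_0^s|(Vu)_0|\lesssim\Lambda s^{3/2}\|G_\zeta\|=o(1)s^{3/2}.
\]
For $s\le1/\eta'$ it follows that $v_0(s)=o(1)(1+s)^{3/2}$, and then that $u_0(s)=e^{iqs}/2\pi+o(1)(1+s)^{5/2}$. The region $s>1/\eta'$ is invisible to Schwartz functions, since $\|G_\zeta\|^2\lesssim1/\eta'$. We conclude that
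\begin{equation}\label{eq:nearfield}
G_\zeta\to\frac{e^{\pm i|y|}}{2\pi|y|}=\big(\tfrac12p^2-\tfrac12\mp i0\big)^{-1}\delta_0\qquad\text{for }\pm\im\zeta>0,
\end{equation}
uniformly on bounded sets of Schwartz functions. The lower sign follows by complex conjugation.

\emph{Step 3: resolvents.} Let $c\in C_0^\infty$, $U=e^{i\eta'\xi\cdot y}$, and $\im(\zeta_2-\bar\zeta_1)\ne0$. Put $b(p)=c(p)/(\xi\cdot p+\zeta_2-\bar\zeta_1)$. Then
\[
(\tilde h-\eta'\bar\zeta_1)Ub-Ub(\tilde h-\eta'\zeta_2)=\eta'Uc+\tfrac12\eta'^2\xi^2Ub-U[V,b],
\]
and $\|[V,b]\|\lesssim\Lambda$. Taking the matrix element between $G_{\zeta_1}$ and $G_{\zeta_2}$ gives
\[
\eta'\langle G_{\zeta_1},UcG_{\zeta_2}\rangle=\langle\delta_0,UbG_{\zeta_2}\rangle-\langle G_{\zeta_1},Ub\,\delta_0\rangle+o(1).
\]
By \eqref{eq:nearfield} the right side converges. If both $\zeta_j$ lie in the upper (lower) half plane, the limit is $\pm2\pi i(2\pi)^{-3}\int_{S^2}b$. If they lie in opposite half planes, it is $0$. By the residue theorem this is \eqref{eq:weyl} for $F_j(s)=(s-\zeta_j)^{-1}$.

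Take in particular $\xi=0$, $\zeta_1=\zeta_2$, and $0\le c\le1$ with $c=1$ on $S^2$. Comparison with \eqref{eq:radiation} shows that $\eta'\|(1-c)G_\zeta\|^2\to0$. Hence the result extends to $c\in C_0^\infty+\C$.

\emph{Step 4: general functions.} Let $d\nu$ be the spectral measure of $(h-\mu)/\eta$ for $\delta_x\sigma$, divided by $\kappa\eta$. By \eqref{eq:radiation} its Poisson integrals converge to those of $ds/2\pi^2$. Hence $(1+s^2)^{-1}d\nu$ converges weakly, without loss of mass. For every $F$ as in the theorem we thus have
\[
(\kappa\eta)^{-1}\|F((h-\mu)/\eta)\delta_x\sigma\|^2\to\|F\|_{L^2}^2/2\pi^2 .
\]
It therefore suffices to prove \eqref{eq:weyl} for $F_1$ and $F_2$ in sets whose spans are dense in $L^2(\R)$. We take $(s-\zeta)^{-1}$ with $|\im\zeta|=1$ for $F_1$ and with $|\im\zeta|=2$ for $F_2$. These are covered by Step~3.
\end{proof}

That non-recurrence improves pointwise bounds on eigenfunctions is known for smooth operators from the work of Sogge and Zelditch \cite{SZ}. The approach through defect measures is due to Galkowski \cite{Ga}. We need a version that requires only $C^1$ convergence of the potentials.

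\begin{proof}[Proof of Theorem~\ref{thm:few}]
Consider sequences $Z\to\infty$, $\delta\to0$, and $x/\ell_0\to x_*\ne0$, with normalized $\psi\in\Ran\Pi_{\delta Z}$. We must show that $|\psi(x)|^2=o(Z^{5/3})$ along a subsequence.

We rescale lengths by $\ell_0$ and put $\hbar=Z^{-1/3}$. By Lemma~\ref{lem:HF}, on compact subsets of $\R^3\setminus\{0\}$,
\[
Z^{-4/3}(h-\mu)=-\tfrac12\hbar^2\Delta-\phi_1-V+O(\hbar^2),\qquad\|V\|_{C^1}\to0 .
\]
This operator applied to $\psi$ has norm $o(\hbar)$. Along a subsequence, $\psi$ has a semiclassical measure $\fm$ of mass at most $1$ on $(\R^3\setminus\{0\})\times\R^3$, see \cite[Chapter 5]{Zw}. For $a\in C_0^\infty$ we have $\|[V,{\rm Op}_\hbar(a)]\|\lesssim\hbar\|\nabla V\|_\infty=o(\hbar)$, after cutting $V$ off. So the usual proofs show that $\fm$ is supported on $\{\frac12p^2=\phi_1\}$ and is invariant under the classical flow on the set of non-zero angular momentum. Orbits in that set stay away from $0$ and $\infty$, because $r^2\phi_1(r)$ tends to $0$ at both ends.

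Fix $T\ge1$ and let $\kappa_*=(2\phi_1(x_*))^{1/2}$. Call $\omega\in S^2$ \emph{bad} if it is parallel to $x_*$, or if the orbit through $(x_*,\kappa_*\omega)$ is periodic with period at most $T$. The bad set is closed. By Theorem~\ref{thm:aperiodic} it is contained in countably many circles, so it has measure zero. Choose $c\in C_0^\infty(\R^3)$ with $0\le c\le1$, equal to $1$ near the bad set, and with $\int_{S^2}c^2\le1/T$.

By conservation of energy and angular momentum, an orbit can pass through $x_*$ with at most two different momenta. If it starts at $x_*$ in a direction that is not bad, it therefore visits $x_*$ at most twice during $[0,T]$. Let $\mathcal S_r$ be the part of the energy surface with $|y-x_*|\le r$ and $p/\kappa_*\in\supp(1-c)$. By compactness, for all sufficiently small $r$, every orbit starting in $\mathcal S_r$ spends time at most $Cr$ in $\overline{B(x_*,r)}$ during $[0,T]$. Here and below $C$ does not depend on $T$ or $r$. Invariance of $\fm$, and \eqref{eq:window}, give
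\begin{equation}\label{eq:mass}
\fm(\mathcal S_r)\le Cr/T,\qquad\fm\big(\overline{B(x_*,r)}\times\R^3\big)\le Cr .
\end{equation}

Let $\chi$ be a cutoff to $B(x_*,r)$ which is $1$ near $x_*$, with $|\nabla\chi|\le C/r$. In the original units we put
\[
\eta=Z/r,\qquad G=(h-\mu-i\eta)^{-1}\delta_x\sigma,\qquad f=(h-\mu+i\eta)\chi\psi .
\]
Then $\langle\sigma,\psi(x)\rangle=\langle G,f\rangle$. In rescaled variables, $f/Z={\rm Op}_\hbar(a)\psi+o(1)$ with $a=i\chi/r-i\nabla\chi\cdot p$. No mass escapes to infinite momentum, since $\hbar^2\Delta\psi$ is bounded in $L^2_{\rm loc}(\R^3\setminus\{0\})$. On the energy surface $|a|\le C/r$. Writing $c$ for $c(-i\nabla/\kappa)$, we get from \eqref{eq:mass} that
\[
\limsup Z^{-2}\|f\|^2\le C/r,\qquad\limsup Z^{-2}\|(1-c)f\|^2\le C/(rT).
\]
Theorem~\ref{thm:weyl} holds along all sequences with $r\to0$ sufficiently slowly. Hence, for fixed small $r$ and large $Z$,
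\[
\|G\|^2\le Ck_0r/Z,\qquad\|cG\|^2\le Ck_0r/(ZT).
\]
Therefore
\[
|\langle\sigma,\psi(x)\rangle|\le\|cG\|\|f\|+\|G\|\|(1-c)f\|\le C(k_0Z/T)^{1/2}.
\]
Since $k_0Z=Z^{5/3}$ and $T$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
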